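\documentclass[10pt,a4paper,reqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[top=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\dd}{\mathrm{d}}

\title{Spectral stability of topological entropy via barcodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that topological entropy is lower semicontinuous in the spectral metric for Hamiltonian diffeomorphisms of the torus, the cylinder and the plane. The main step shows that the spectral norm on the torus is equivalent to a Hofer norm in which the Hamiltonian is divided by the amount of rotation.
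\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\T=\R^2/\Z^2$ carry the form $\omega=\dd x\wedge \dd y$, and let $\Ham(\T)$ be its group of Hamiltonian diffeomorphisms. The vector field of a Hamiltonian $H$ is $X_H=(-\partial_yH,\partial_xH)$. Floer homology over $\Z_2$ assigns spectral invariants $c(\alpha,H)$ to the homology classes $\alpha\neq0$ of $\T$ \cite{Schwarz}. The spectral norm of the time-one map $\phi$ of $H$ is
\[
\gamma(\phi)=c([\T],H)-c([\mathrm{pt}],H).
\]
It is a conjugation invariant norm. It is bounded above by Hofer's norm and it is $C^0$-continuous \cite{Seyfaddini}. So the perturbations that are small for $\gamma$ include both the Hofer-small and the $C^0$-small ones.

A compactly supported Hamiltonian diffeomorphism of the plane, or of the cylinder $S^1\times(-1,1)$, extends by the identity to a large square torus, which contains the cylinder as a horizontal band. Its spectral norm is the norm of this extension, which does not depend on the torus \cite{HLS,GanorTanny}.

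Alves and Meiwes \cite{AM} proved that the topological entropy $\htop$ is lower semicontinuous in Hofer's metric on surfaces. To our knowledge, the corresponding question for the spectral metric has been open on every surface. We answer it in the flat case.

\begin{thm}\label{thm:entropy}
Let $M$ be the torus, the cylinder or the plane, and let $\phi$ be a compactly supported Hamiltonian diffeomorphism of $M$. For every $\epsilon>0$ there is $\delta>0$ such that
\[
\gamma(\psi\phi^{-1})<\delta \quad\Longrightarrow\quad \htop(\psi)>\htop(\phi)-\epsilon
\]
for all compactly supported Hamiltonian diffeomorphisms $\psi$ of $M$.
\end{thm}

This follows from a stability result for braids. The trajectories of a finite set $P$ of fixed points of $\phi\in\Ham(\T)$ form a closed braid in $S^1\times\T$. Since $\Ham(\T)$ is simply connected \cite[Section 7.2]{Polterovich}, the isotopy class of this braid depends only on $(\phi,P)$.

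\begin{thm}\label{thm:braid}
Let $P$ be a finite set of non-degenerate fixed points of $\phi\in\Ham(\T)$ whose trajectories are freely homotopic. There is $\delta>0$ such that every non-degenerate $\psi\in\Ham(\T)$ with $\gamma(\psi\phi^{-1})<\delta$ has a set of fixed points whose braid is isotopic to the braid of $P$.
\end{thm}

Both theorems rest on a geometric description of $\gamma$. For $\phi\in\Ham(\T)$ and $z\in\T$, let $\rho_\phi(z)\in\R$ be the angle of the vector $\dd\phi_z(\partial_x)$, followed continuously along a Hamiltonian isotopy from the identity to $\phi$. Consider a piecewise smooth path $(\phi_s)_{0\le s\le S}$ with $\partial_s\phi_s=X_{K_s}\circ\phi_s$, where $K_s$ need not be normalised. Its \emph{weighted length} is
\[
\int_0^S |K_s|_{\phi_s}\,\dd s,\qquad\text{where}\quad |K|_\phi:=\max_{z\in\T}\frac{|K(\phi(z))|}{1+|\rho_\phi(z)|}.
\]
Let $\nu(\phi)$ be the infimum of the weighted lengths of paths from the identity to $\phi$.

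\begin{thm}\label{thm:main}
For every $\phi\in\Ham(\T)$,
\[
\tfrac1{22}\,\gamma(\phi)\le\nu(\phi)\le 73\,\gamma(\phi).
\]
\end{thm}

Call $c'\colon\Ham(\T)\to\R$ a \emph{graded selector} if it is Lipschitz in Hofer's metric and if, for non-degenerate $\phi$, the number $c'(\phi)$ is the mean-normalised action of a contractible orbit of Conley--Zehnder index $\pm1$. The spectral invariant of $[\T]$ is an example.

\begin{cor}\label{cor:selector}
Any two graded selectors satisfy $|c'(\phi)-c''(\phi)|\le 22\cdot73\,\gamma(\phi)$.
\end{cor}

\subsection{Relation to previous work.}

Our starting point is the following converse to the inequalities of Kislev and Shelukhin \cite{KS}. Here $d_H$ is the Lagrangian Hofer distance and $\beta_1\ge\beta_2\ge\dots$ are the lengths of the finite bars in Floer homology.

\begin{thm}[\cite{Dietzsch}]
If two equators $L,L'$ of the cylinder meet transversely in $2n$ points, then $d_H(L,L')\le\sum_{j=1}^{n-1}2^j\beta_j(L,L')+\gamma(L,L')$.
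\end{thm}

Dietzsch shows that the shortest bar comes from a \emph{leaf}, that is, an empty embedded bigon. She removes it by Khanevsky's construction \cite{Khanevsky} and follows the remaining bars by stability. We use this strategy, though not the theorem itself. The difference is that we shrink all leaves at the same time, for all circles of a foliation. The cost is then governed by the longest bar instead of a sum over the bars, provided that it is measured by weighted length.

Braid stability in Hofer's metric is due to Alves and Meiwes \cite{AM}; see also \cite{Hutchings,Grunder}. The closest result to ours is by Alves, Meiwes and Sohn \cite{AMS}. They prove braid stability for a metric $d_{\mathrm{im}}$ built from Connery-Grigg's invariant $c_{\mathrm{im}}$ \cite{CG}, and they obtain robustness of entropy under deformations of small area. That metric bounds the spectral metric from above, so their result does not give ours. The invariant $c_{\mathrm{im}}$ of the fundamental class is a graded selector. Hence Corollary \ref{cor:selector} also shows that the two metrics are bi-Lipschitz equivalent on $\Ham(\T)$. Our proofs do not use \cite{AMS} or \cite{CG}. The argument with positivity of intersections in section \ref{sec:braids} is adapted from \cite{AM}.

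Deforming an area-preserving map by a Hamiltonian equal to an angle is an idea from Lagrangian mean curvature flow \cite{Wang}, and the relation between angle and index is used in \cite{ThomasYau}. Straightening a foliation by shortening its curves is a folklore idea.

The results of \cite{AM} hold on all closed surfaces. Our method needs a foliation by circles, and we do not obtain Theorem \ref{thm:entropy} for the sphere or for surfaces of higher genus.

\subsection{Outline of proof}

The upper bound in Theorem \ref{thm:main} has a base case and a deformation step.

\textit{Base case:} If $\chi$ sends all horizontal circles to graphs, then it has a generating function. This gives the following lemma.

\begin{lem}\label{lem:base}
If $\chi\in\Ham(\T)$ and $|\rho_\chi|<\pi/2$ everywhere, then $\nu(\chi)\le\frac12\gamma(\chi)$.
\end{lem}

\textit{Deformation step:} For a general $\phi$, we compare the images of the horizontal circles with the straight circles of slope $\pm1$. All finite bars have length at most $\gamma(\phi)$. We move the images by a curvature flow under which almost every bar shrinks at least at unit speed. This deletes almost all leaves in time $2\gamma(\phi)$ and leads to the next statement.

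\begin{prop}\label{prop:flow}
Every $\phi\in\Ham(\T)$ is joined by a path of weighted length at most $6\gamma(\phi)$ to some $\chi$ with $|\rho_\chi|<\pi/2$.
\end{prop}

We have no bound on the Hofer length of this path. However, its Hamiltonian is large only where the rotation is large, and fixed points in those regions have large index. So Floer homology in a fixed degree changes slowly along the path. In particular:

\begin{prop}\label{prop:lipschitz}
If $\phi$ and $\chi$ are joined by a path of weighted length $w$, then $|\gamma(\phi)-\gamma(\chi)|\le22w$.
\end{prop}

These three statements imply Theorem \ref{thm:main}. The lower bound is Proposition \ref{prop:lipschitz} for paths that start at the identity. For the upper bound, take $\chi$ from Proposition \ref{prop:flow}. Reversing a path preserves its weighted length, so
\[
\nu(\phi)\le6\gamma(\phi)+\tfrac12\gamma(\chi)\le6\gamma(\phi)+\tfrac12(1+22\cdot6)\gamma(\phi)\le73\gamma(\phi).
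\]

\subsection{Organisation of the paper}

Section \ref{sec:HF} collects the Floer theory that we need. Section \ref{sec:deletion} constructs the flow and proves Proposition \ref{prop:flow} and Lemma \ref{lem:base}. In section \ref{sec:continuation} we estimate continuation maps and prove Proposition \ref{prop:lipschitz} and Corollary \ref{cor:selector}. Theorems \ref{thm:braid} and \ref{thm:entropy} are proved in section \ref{sec:braids}.

\section{Persistent Floer homology}\label{sec:HF}

\subsection{Lagrangian Floer complex}\label{subsec:lag}

Let $L_y=\R/\Z\times\{y\}$, oriented by $\partial_x$, and let $C=\phi(L_y)$ for some $\phi\in\Ham(\T)$. The tangent angle of $C$ is the function $\theta\colon C\to\R$ given by $\theta(\phi(z))=\rho_\phi(z)$. For $c\in\R/\Z$ consider the diagonal circles
\[
D_c^{\pm}=\{x\mp y=c\}.
\]
They make the angle $\vartheta=\pm\pi/4$ with the horizontal. Let $D$ be one of them, transverse to $C$, and lift $D$ and $C$ to lines $\tilde D,\tilde C\subset\R^2$. Since $(1,0)$ and $(1,\pm1)$ generate $\Z^2$, the projection identifies $\tilde D\cap\tilde C$ with $D\cap C$.

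The complex $\CF(D,C)$ is generated over $\Z_2$ by $D\cap C$. Its differential counts \emph{lunes} from $q$ to $p$. These are orientation-preserving immersed half discs whose boundary runs from $q$ to $p$ along $D$ and returns along $C$. This complex agrees with the analytic one \cite{SRS}.

The action $\mathcal A$ is defined up to a constant as follows. The difference $\mathcal A(q)-\mathcal A(p)$ is the signed area of the loop that runs from $q$ to $p$ along $\tilde D$ and returns along $\tilde C$. The degree of an intersection point is
\[
\deg z=\big\lfloor(\theta(z)-\vartheta)/\pi\big\rfloor .
\]
For a lune from $q$ to $p$, the difference $\theta(q)-\theta(p)$ is the sum of its two interior angles. It follows that $\deg q=\deg p+1$.

\subsection{The barcode}

Write $\beta_1(D,C)\ge\beta_2(D,C)\ge\dots$ for the lengths of the finite bars, followed by zeros. We use two standard facts.

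\begin{enumerate}
\item[(B1)] Each finite bar has the form $[\mathcal A(p),\mathcal A(q))$ with $\deg q=\deg p+1$. By invariance of graded Floer homology, there is exactly one infinite bar, and it has the degree of the point $D\cap L_y$. Hence $\#(D\cap C)$ is one plus twice the number of finite bars. Moreover, $D\cap C$ contains a point with
\begin{equation}\label{eq:range}
\theta\in\big(-\tfrac{3\pi}4,\tfrac\pi4\big)\ \text{ if }D=D_c^+,\qquad \theta\in\big(-\tfrac{\pi}4,\tfrac{3\pi}4\big)\ \text{ if }D=D_c^-.
\end{equation}
\item[(B2)] If $g\in\Ham(\T)$ and both $C$ and $g(C)$ are transverse to $D$, then
\[
|\beta_j(D,g(C))-\beta_j(D,C)|\le\gamma(g)\qquad\text{for all }j.
\]
This is the stability theorem of Kislev and Shelukhin \cite{KS}. Multiplication by the units of the Hamiltonian Floer homologies of $g$ and $g^{-1}$ interleaves the two persistence modules, with total shift $\gamma(g)$.
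\end{enumerate}
The pair $(D,L_y)$ has no finite bars. So (B2) gives
\begin{equation}\label{eq:initial}
\beta_1(D,\phi(L_y))\le\gamma(\phi).
\end{equation}

\subsection{Hamiltonian Floer complex}

Let $z$ be a fixed point of $\psi\in\Ham(\T)$, with trajectory $z(t)$. Let $\Delta(z)$ be its mean index in the constant trivialisation of $T\T$. It depends continuously on the linearised flow, and it is an even integer if $\dd\psi_z$ has the eigenvalue $1$. If $z$ is non-degenerate, its Conley--Zehnder index satisfies $|\mu(z)-\Delta(z)|\le1$.

The linearised flow acts on angles by an increasing map $f\colon\R\to\R$ that commutes with translation by $\pi$. The translation number of $f$ is $\pm\pi\Delta(z)$. For any map of this kind, $f(\theta)-\theta$ varies by less than $\pi$. Therefore
\begin{equation}\label{eq:rho}
|\rho_\psi(z)|\le\pi(|\Delta(z)|+1),\qquad |\rho_{g\phi}(z')-\rho_g(\phi(z'))-\rho_\phi(z')|\le\pi,
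\end{equation}
where the second inequality holds for all $g,\phi\in\Ham(\T)$ and $z'\in\T$.

Let $u\colon\R\times S^1\to\T$ solve the equation $\partial_\sigma u+J_{\sigma,t}(\partial_tu-X_{H_{\sigma}})=0$ for a homotopy $H_\sigma$ from $H_-$ to $H_+$. Suppose that it has energy $E(u)<\infty$ and ends $z_\pm$. Its \emph{action drop} is
\begin{equation}\label{eq:drop}
\begin{split}
\mathcal D(u)&:=\int_0^1H_-(t,z_-(t))\,\dd t-\int_0^1H_+(t,z_+(t))\,\dd t+\int u^*\omega\\
&\phantom{:}=E(u)-\iint(\partial_\sigma H_\sigma)(t,u)\,\dd t\,\dd\sigma .
\end{split}
\end{equation}
It is additive under gluing and invariant under homotopy of $u$.

Let $\Lambda$ be the Novikov field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\Z_2$ and $\lambda_i\to\infty$. Fix a free homotopy class of loops. For non-degenerate $H$, the complex $\CF(H)$ is generated over $\Lambda$ by the orbits in this class and is graded by $\mu$. In differentials, continuation maps and chain homotopies, a cylinder $u$ is counted with weight $T^{\mathcal D(u)}$. The \emph{valuation} of a linear map is the smallest exponent that occurs in its matrix.

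For contractible orbits, $\mathcal D(u)$ is the difference of the actions of the ends. In that case a map of valuation at least $-r$ raises action by at most $r$. The classes $[\T]$ and $[\mathrm{pt}]$ lie in the degrees $\pm1$ and are preserved by continuation maps.

Let $J_0$ be the standard complex structure. We will use the following consequence of Floer compactness, which holds because $\T$ carries no spheres.

\begin{enumerate}
\item[(C)] Suppose that the data $(H_\sigma,J_{\sigma,t})$ of solutions $u_n$ converge, uniformly with all derivatives, to $\sigma$-independent data $(H,J_0)$, and that $E(u_n)\to0$. Then for any sequence $\sigma_n$, a subsequence of the loops $u_n(\sigma_n,\cdot)$ converges to a $1$-periodic orbit of $H$.
\end{enumerate}

\section{Deletion of all leaves}\label{sec:deletion}

Proposition \ref{prop:flow} is trivial for the identity. So we fix $\phi\neq\mathrm{id}$ and put $\delta=\gamma(\phi)>0$.

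\subsection{Hamiltonian isotopy.}

Let $0<\epsilon<\pi/4$; it will be chosen at the end, depending on $\phi$. Take a smooth, non-negative, $\pi/2$-periodic function that is supported in the intervals $[\vartheta,\vartheta+\epsilon]$, $\vartheta\in\frac\pi4+\frac\pi2\Z$, and has integral $1$ over each of them. Define $a\colon\R\to\R$ by requiring that $a(0)=0$ and that $a'-1$ is this function. At most $2|\theta|/\pi+1$ of these intervals meet the segment between $0$ and $\theta$. Hence
\begin{equation}\label{eq:a}
a'\ge1,\qquad |a(\theta)|\le2(1+|\theta|),\qquad a(\vartheta+\epsilon)-a(\vartheta)\ge1\quad\text{for }\vartheta\in\tfrac\pi4+\tfrac\pi2\Z .
\end{equation}

On an oriented curve, let $l$ be arclength, $n$ the left unit normal and $\kappa=\partial_l\theta$ the curvature. We move curves with velocity $Vn$, where
\begin{equation}\label{eq:flow}
V=a'(\theta)\kappa=\partial_l\,a(\theta).
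\end{equation}
This law is uniformly parabolic and does not depend on the orientation of the curve. For such laws we have the following special case of a theorem of Oaks, which builds on work of Angenent \cite{Angenent}.

\begin{thm}[\cite{Oaks}]
Let $g$ be smooth, positive and $\pi$-periodic. A smooth embedded circle in $\T$ that moves with normal velocity $g(\theta)\kappa$ stays embedded. It either exists for all time or shrinks to a point in finite time.
\end{thm}

Let $C_y(s)$ be the solution of (\ref{eq:flow}) with $C_y(0)=\phi(L_y)$. It is not contractible, so it exists for all $s\ge0$. It depends smoothly on $(y,s)$. Along the flow,
\begin{equation}\label{eq:evolution}
\partial_s\theta=\partial_lV=\partial_l^2a(\theta),\qquad \partial_s(\dd l)=-\kappa V\,\dd l .
\end{equation}
So neither the length of $C_y(s)$ nor $\max|\theta|$ increases. Let $\ell_0$ and $\Theta$ be upper bounds for these two quantities at $s=0$, valid for all $y$. They do not depend on $\epsilon$.

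\begin{lem}\label{lem:isotopy}
There is a path $(\phi_s)_{s\ge0}$ in $\Ham(\T)$ with $\phi_0=\phi$ and $\phi_s(L_y)=C_y(s)$ for all $y$. It is generated by Hamiltonians $K_s$ with $|K_s|_{\phi_s}\le2$.
\end{lem}

\begin{proof}
Let $\Xi_s(\cdot,y)$ be the parametrisation of $C_y(s)$ with $\Xi_0=\phi$ and $\partial_s\Xi_s=Vn$. The function $w=\langle\partial_y\Xi_s,n\rangle$ solves the linearisation of (\ref{eq:flow}),
\[
\partial_sw=\partial_l\big(a'(\theta)\,\partial_lw\big)+a'(\theta)\kappa^2w .
\]
It is positive at $s=0$, so it stays positive by the maximum principle. Thus $\Xi_s$ is a local diffeomorphism of $\T$. It is homotopic to the identity, and hence it is a diffeomorphism. The tangent angles of the circles $C_y(s)$ therefore define a smooth function $\theta_s\colon\T\to\R$.

Put $K_s=a(\theta_s)$, and let $\phi_s$ be the path that it generates from $\phi$. Along $C_y(s)$ we have $\langle X_{K_s},n\rangle=\partial_lK_s=V$. So $\phi_s(L_y)=C_y(s)$, and $\rho_{\phi_s}=\theta_s\circ\phi_s$ by continuity in $s$. Now (\ref{eq:a}) gives $|K_s|_{\phi_s}\le2$.
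\end{proof}

\subsection{Effect on the barcode}

Fix $y$ and a sign, and write $D_c=D_c^\pm$, $\vartheta=\pm\pi/4$ and $C(s)=C_y(s)$. As long as $C(s)$ is transverse to $D_c$, the intersection points move smoothly. The action difference of two of them is a signed area, which changes by the flux of $V$ through the arc between them. By (\ref{eq:flow}),
\begin{equation}\label{eq:speed}
\frac{\dd}{\dd s}\big(\mathcal A(q)-\mathcal A(p)\big)=-\big(a(\theta(q))-a(\theta(p))\big).
\end{equation}
In particular, every leaf shrinks, and the flow deletes it when its area reaches zero. The next lemma records the effect on all bars. Let $N(c,s)=\#(D_c\cap C(s))$.

\begin{lem}\label{lem:bars}
For almost every $c$ we have $N(c,2\delta)\le N(c,0)$. Moreover, there is a set $Z\subset\R/\Z$ of measure at most $4\epsilon\ell_0$ such that, for $c\notin Z$, the circles $D_c$ and $C(2\delta)$ meet in a single point, transversely.
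\end{lem}

\begin{proof}
By the theorems of Sard and Fubini, almost every $c$ has the following property. The times $s\in[0,2\delta]$ at which $C(s)$ is transverse to $D_c$ form a relatively open set of full measure that contains $0$ and $2\delta$. Fix such a $c$. By Lemma \ref{lem:isotopy} and (B2), the numbers $\beta_j(s):=\beta_j(D_c,C(s))$ extend to Lipschitz functions on $[0,2\delta]$.

Consider a transverse time at which $\beta_j$ is positive and differentiable. Near this time, $\beta_j$ always agrees with one of finitely many smooth functions $\mathcal A(q)-\mathcal A(p)$ with $\deg q=\deg p+1$. So its derivative is given by (\ref{eq:speed}) for one such pair. For this pair,
\[
\theta(p)<\vartheta+\pi\deg q<\theta(q).
\]
Hence $\beta_j'<0$. It follows that no $\beta_j$ increases, and (B1) gives the first claim.

Call $(c,s)$ \emph{slow} if $C(s)$ meets $D_c$ at an angle at most $\epsilon$. If $(c,s)$ is not slow, then $\theta(q)>\vartheta+\pi\deg q+\epsilon$, and so $\beta_j'\le-1$ by (\ref{eq:a}).

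Along $C(s)$, the function $x\mp y$ satisfies
\begin{equation}\label{eq:coarea}
|\partial_l(x\mp y)|=\sqrt2\,|\sin(\theta-\vartheta)| .
\end{equation}
So, for each $s$, the set of $c$ for which $(c,s)$ is slow has measure at most $2\epsilon\ell_0$. Let $Z$ consist of those $c$ that are slow for a set of times in $[0,2\delta]$ of measure at least $\delta$, together with the null set excluded above. By Fubini's theorem, $|Z|\le4\epsilon\ell_0$.

Let $c\notin Z$ and suppose that $\beta_1(2\delta)>0$. Then $\beta_1$ is positive on all of $[0,2\delta]$, and it decreases by more than $\delta$ on this interval. This contradicts $\beta_1(0)\le\delta$, which is (\ref{eq:initial}). So there are no finite bars at time $2\delta$, and (B1) gives the second claim.
\end{proof}

\subsection{Effect on the slope}

We first show that the steep part of each curve becomes short. We then show that a short steep part disappears quickly.

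\begin{lem}\label{lem:steep}
The length of the set $\{|\theta|\ge\pi/3\}\subset C_y(2\delta)$ tends to $0$ as $\epsilon\to0$, uniformly in $y$.
\end{lem}

\begin{proof}
Let $Z^\pm$ and $N^\pm$ be as in Lemma \ref{lem:bars}, for the two signs. If a point of $C_y(2\delta)$ lies on $D_c^\pm$ with $c\notin Z^\pm$, then its angle lies in the corresponding range in (\ref{eq:range}).

Consider a point with $\theta\ge\pi/3$. It lies on some $D_c^+$ with $c\in Z^+$. If $|\sin(\theta-\frac\pi4)|<\sin\frac\pi{12}$, then $\theta>\frac{3\pi}4$. In that case the point also lies on some $D_c^-$ with $c\in Z^-$, and $|\sin(\theta+\frac\pi4)|\ge\sin\frac\pi{12}$. Points with $\theta\le-\pi/3$ are treated symmetrically. So (\ref{eq:coarea}) and the area formula give
\[
\sqrt2\,\sin\tfrac\pi{12}\cdot\mathrm{length}\{|\theta|\ge\tfrac\pi3\}\le\sum_\pm\int_{Z^\pm}N^\pm(c,2\delta)\,\dd c\le\sum_\pm\int_{Z^\pm}N^\pm(c,0)\,\dd c .
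\]

It remains to bound the right-hand side. Let $f\colon\R/\Z\to\R/\Z$ be the composition of $\phi(\cdot,y)$ with the function $x\mp y$. There is a constant $A$, independent of $y$ and $\epsilon$, with $|f'|,|f''|\le A$. Divide $\R/\Z$ into $m>A$ equal arcs. On an arc that contains a zero of $f'$, we have $\int|f'|\le A/m^2$. On every other arc, $f$ is injective. Hence
\[
\int_{Z^\pm}N^\pm(c,0)\,\dd c\le\frac Am+m|Z^\pm|\le\frac Am+4m\epsilon\ell_0 .
\]
Let first $\epsilon\to0$ and then $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
Let $G(\theta)=\max(|\theta|-\frac\pi3,0)^3$, and put $I(s)=\int_{C_y(s)}G(\theta)\,\dd l$. By (\ref{eq:evolution}) and an integration by parts,
\[
I'(s)=-\int\big(G''(\theta)+G(\theta)\big)a'(\theta)\kappa^2\,\dd l\le-\int G''(\theta)\kappa^2\,\dd l .
\]
Also $I(2\delta)$ is at most $\Theta^3$ times the length in Lemma \ref{lem:steep}.

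Suppose that $\max|\theta|\ge5\pi/12$ on $C_y(3\delta)$. Then the same holds at every time $s\in[2\delta,3\delta]$. By (\ref{eq:range}), $\theta$ takes a value below $\pi/4$ and a value above $-\pi/4$. So $C_y(s)$ contains an arc on which $|\theta|$ runs from $3\pi/8$ to $5\pi/12$ and stays between these values.

Put $\alpha=\pi/24$. On this arc we have $G\ge\alpha^3$ and $G''\ge6\alpha$, and $\theta$ changes by $\alpha$. So the arc has length at most $I(s)/\alpha^3$, and the Cauchy--Schwarz inequality gives
\[
I'(s)\le-\frac{6\alpha^6}{I(s)}.
\]
Integrating over $[2\delta,3\delta]$ yields $I(2\delta)^2\ge12\alpha^6\delta$. By Lemma \ref{lem:steep}, we can choose $\epsilon$ so small that this fails for every $y$.

For this $\epsilon$, the map $\chi=\phi_{3\delta}$ satisfies $|\rho_\chi|<5\pi/12$. By Lemma \ref{lem:isotopy}, the path $(\phi_s)_{0\le s\le3\delta}$ has weighted length at most $6\delta$.
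\end{proof}

\subsection{The base case}

\begin{proof}[Proof of Lemma \ref{lem:base}]
Lift $\chi$ along a Hamiltonian isotopy to a map $(x,y)\mapsto(X,Y)$ of $\R^2$. By assumption $\partial X/\partial x>0$, so $(X,y)$ are global coordinates. The form $(Y-y)\,\dd X+(x-X)\,\dd y$ is closed. Hence there is a function $F(X,y)$ with
\[
Y=y+F_X,\qquad x=X+F_y,\qquad 1+F_{Xy}>0 .
\]
The derivatives $F_X$ and $F_y$ are periodic. Since $\dd x\wedge\dd y=(1+F_{Xy})\,\dd X\wedge\dd y$, their means are the means of $Y-y$ and $x-X$ with respect to $\omega$. These vanish because $\chi$ is Hamiltonian. So $F$ is periodic.

For $\tau\in[0,1]$ we have $1+\tau F_{Xy}>0$, so $\tau F$ defines a diffeomorphism $\chi_\tau$ of $\T$ by the same formulas. Differentiating them shows that the path $\chi_\tau$, from the identity to $\chi$, is generated by $K_\tau(X,Y)=F(X,y)$. After subtracting a constant from $F$, we get
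\[
\nu(\chi)\le\tfrac12(\max F-\min F).
\]

The contractible orbits of $\chi_\tau$ are the critical points of $F$, and their actions are the critical values of $\tau F$. So each spectral invariant of the path up to time $\tau$, divided by $\tau$, is a critical value of $F$. This quotient is continuous in $\tau\in(0,1]$, and hence constant by Sard's theorem. As $\tau\to0$, we have $K_\tau\to F$ uniformly. The quotient therefore tends to $\max F$ for $[\T]$ and to $\min F$ for $[\mathrm{pt}]$. Thus $\gamma(\chi)=\max F-\min F$.
\end{proof}

\section{Continuation in a fixed degree}\label{sec:continuation}

Let $(\psi_s)_{0\le s\le S}$ be a path generated by $K_s$. After a reparametrisation, which preserves weighted length, we may assume that it is smooth. Generate $\psi_0$ by a Hamiltonian $H$ that vanishes for $t\notin(0,\frac12)$. Choose a smooth function $\lambda\colon[0,1]\to[0,1]$ that vanishes on $[0,\frac12]$ and equals $1$ near $1$. Then
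\[
H^s_t=H_t+s\lambda'(t)K_{s\lambda(t)}
\]
generates $\psi_s$. Along a trajectory $z(t)$ of $H^s$, the function $\partial_sH^s_t(z(t))$ is the $t$-derivative of $\lambda(t)K_{s\lambda(t)}(z(t))$. So for every fixed point $z$ of $\psi_s$,
\begin{equation}\label{eq:variation}
\int_0^1\partial_sH^s_t(z(t))\,\dd t=K_s(z).
\end{equation}

For a large integer $N$, put $s_j=jS/N$. Choose non-degenerate regular Floer data $(H_j,J_j)$ within $C^N$-distance $N^{-2}$ of $(H^{s_j},J_0)$. If $H^{s_j}$ is non-degenerate, we take $H_j=H^{s_j}$.

Fix a non-decreasing function $\eta\colon\R\to[0,1]$ that vanishes for $\sigma\le0$ and equals $1$ for $\sigma\ge1$. Use it to interpolate linearly between $H_{j-1}$ and $H_j$, and interpolate between $J_{j-1}$ and $J_j$ as well. Make these homotopies regular by perturbations of $C^N$-size $N^{-2}$ supported in $\sigma\in[0,1]$. We obtain continuation maps
\[
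\Phi_j\colon\CF(H_{j-1})\to\CF(H_j),\qquad\Psi_j\colon\CF(H_j)\to\CF(H_{j-1}).
\]

\begin{lem}\label{lem:continuation}
Let $m\ge1$. Let $b\colon[0,S]\to[0,\infty)$ be continuous, and suppose that $|K_s(z)|\le b(s)$ for every fixed point $z$ of $\psi_s$ with $|\Delta(z)|\le m+1$. Let $B>\int_0^Sb\,\dd s$. Then for all large $N$ there are numbers $r_j\ge0$ with $\sum_jr_j<B$, such that $\Phi_j$ and $\Psi_j$ have valuation at least $-r_j$ in all degrees $|\mu|\le m$.
\end{lem}

We first derive two consequences and then prove the lemma.

\begin{proof}[Proof of Proposition \ref{prop:lipschitz}]
Take $m=1$ and contractible orbits. If $|\Delta(z)|\le2$, then $|\rho_{\psi_s}(z)|\le3\pi$ by (\ref{eq:rho}). Since $1+3\pi<11$, the lemma applies with $b(s)=11|K_s|_{\psi_s}$. So in the degrees $\pm1$, the maps $\Phi_N\cdots\Phi_1$ and $\Psi_1\cdots\Psi_N$ raise action by less than $B$. Let $N\to\infty$ and then $B\to11w$. We find that each of the two spectral invariants changes by at most $11w$.
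\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:selector}]
Take a path from the identity to $\phi$, of weighted length $w$. By parametric transversality, after an arbitrarily $C^\infty$-small perturbation, the maps $\psi_s$ are non-degenerate for $s$ in an open set of full measure. The function $c'(\psi_s)$ is Lipschitz. On this open set it agrees locally with one of finitely many smooth action functions of orbits of index $\pm1$.

By (\ref{eq:variation}), its derivative is therefore almost everywhere of the form $K_s(z)-\int_\T K_s\,\omega$, with $|K_s(z)|\le11|K_s|_{\psi_s}$. The same holds for $c''$. Both selectors vanish at the identity, by continuity. Letting the perturbation tend to zero gives $|c'(\phi)-c''(\phi)|\le22w$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:continuation}]
Fix $\epsilon>0$ with $\int b+\epsilon S<B$, and put $r_j=(b(s_j)+\epsilon)S/N$. Then $\sum r_j<B$ for large $N$. We treat $\Phi_j$; the argument for $\Psi_j$ is the same.

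Suppose that the claim fails along a sequence $N\to\infty$. Then there are indices $j=j(N)$ and cylinders $u_N$, with ends of index $|\mu|\le m$, such that $\mathcal D(u_N)<-r_j$. We may assume that $s_j\to s_*$. By (\ref{eq:drop}),
\begin{equation}\label{eq:contradiction}
E(u_N)+\frac SN\big(b(s_j)+\epsilon\big)<\frac SN\int_0^1\eta'(\sigma)\int_0^1\partial_sH_t^{s}\big|_{s=s_j}(u_N(\sigma,t))\,\dd t\,\dd\sigma+O(N^{-2}).
\end{equation}
In particular $E(u_N)\to0$, so (C) applies with $H=H^{s_*}$.

The closures of the sets $u_N(\R\times\{0\})$ are compact and connected. Along a subsequence, they converge in the Hausdorff metric to a compact connected set $Y$. By (C), $Y$ consists of fixed points of $\psi_{s_*}$. It contains a limit of ends of the $u_N$, and at this point $|\Delta|\le m+1$.

If $Y$ has more than one point, then none of its points is an isolated fixed point. All of them then have the eigenvalue $1$, so $\Delta$ takes even integer values on $Y$. By continuity, $\Delta$ is constant on $Y$. In either case, $|\Delta|\le m+1$ on all of $Y$.

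By (C) and (\ref{eq:variation}), the inner integral in (\ref{eq:contradiction}) is therefore at most $b(s_*)+o(1)$, uniformly in $\sigma$. Multiplying (\ref{eq:contradiction}) by $N/S$ and passing to the limit gives $b(s_*)+\epsilon\le b(s_*)$, which is absurd.
\end{proof}

\section{Braids and entropy.}\label{sec:braids}

Let $\phi$ and $P$ be as in Theorem \ref{thm:braid}, and put $k=\#P$. Generate $\phi$ by a Hamiltonian $H$ that vanishes for $t\notin(0,\frac12)$. All complexes in this section are taken in the free homotopy class of the trajectories of $P$.

For $H'$ that is $C^\infty$-close to $H$, each orbit in $P$ continues to a unique nearby orbit of $H'$, of the same index. We denote the resulting set by $P$ again; its braid is isotopic to the original one. The proof of Theorem \ref{thm:braid} uses two lemmas, which we prove afterwards.

\begin{lem}\label{lem:gap}
There are $\epsilon_0>0$ and a $C^\infty$-neighbourhood of $(H,J_0)$ with the following property. For non-degenerate Floer data in this neighbourhood, every cylinder of positive energy with an end in $P$ has energy at least $\epsilon_0$.
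\end{lem}

\begin{lem}\label{lem:linking}
Let $P_0,P_1,\dots,P_n=P_0$ be $k$-element sets of orbits of non-degenerate Hamiltonians, all in one free homotopy class. Suppose that, for each $j$, the elements of $P_{j-1}$ are joined bijectively to those of $P_j$ by $k$ solutions of a single continuation equation. Then the braids of all the $P_j$ are isotopic.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:braid}]
Put
\[
m=2+\max_{p\in P}|\mu(p)|,\qquad A=1+\pi(m+3)+\max|\rho_\phi|,\qquad\delta=\frac{\epsilon_0}{150A}.
\]
Let $\psi$ be non-degenerate with $\gamma(\psi\phi^{-1})<\delta$. By Theorem \ref{thm:main}, there is a path $g_s$ from the identity to $\psi\phi^{-1}$ of weighted length less than $73\delta$. Let $K_s$ generate it. The same Hamiltonians generate the path $\psi_s=g_s\phi$ from $\phi$ to $\psi$.

Let $z$ be a fixed point of $\psi_s$ with $|\Delta(z)|\le m+1$. By (\ref{eq:rho}), we have $1+|\rho_{g_s}(\phi(z))|\le A$. Since $z=g_s(\phi(z))$, it follows that $|K_s(z)|\le A|K_s|_{g_s}$. So Lemma \ref{lem:continuation} applies with $B=73A\delta$, and $2B<\epsilon_0$. Note that $H^0=H$, and that $H_N$ generates $\psi$.

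There are chain homotopies $R_j$ with $\Psi_j\Phi_j=\mathrm{id}+\partial R_j+R_j\partial$. Since $H_j-H_{j-1}=O(1/N)$, the standard energy estimate shows that $R_j$ has valuation at least $-O(1/N)$. Summing over $j$ gives
\[
\Psi_1\cdots\Psi_N\Phi_N\cdots\Phi_1=\mathrm{id}+\partial R+R\partial,\qquad R=\sum_{j=1}^N\Psi_1\cdots\Psi_{j-1}R_j\Phi_{j-1}\cdots\Phi_1 .
\]
Each summand contains only one factor $R_j$. Hence, in the degrees $|\mu|\le m-1$, the valuation of $R$ is at least $-2B-O(1/N)$. For large $N$ this exceeds $-\epsilon_0$.

By Lemma \ref{lem:gap}, all entries of $\partial$ in a row or a column indexed by $P$ have valuation at least $\epsilon_0$. So the $P\times P$ block of $\partial R+R\partial$ has positive valuation. It follows that the $P\times P$ block of $\Psi_1\cdots\Psi_N\Phi_N\cdots\Phi_1$ has non-zero determinant.

By the Cauchy--Binet formula, there are $k$-element sets of orbits
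\[
P=P_0,\ P_1,\ \dots,\ P_N,\ \dots,\ P_{2N}=P
\]
such that the minor of the $j$-th factor between $P_{j-1}$ and $P_j$ is non-zero. A non-zero minor yields $k$ cylinders that join $P_{j-1}$ bijectively to $P_j$. By Lemma \ref{lem:linking}, the set $P_N$ of fixed points of $\psi$ has the required braid.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
Let $p\in P$. Choose $r\in(0,\frac14)$ such that no other $1$-periodic orbit of $H$ lies within $C^0$-distance $2r$ of $p(t)$. For nearby Hamiltonians, the continuation of $p$ is the only orbit within distance $r$. So a cylinder that stays within distance $r$ of $p(t)$ has equal ends and zero area. It therefore has zero energy.

Every other cylinder with an end at this orbit contains a loop $u(\sigma,\cdot)$ at distance exactly $r$ from $p(t)$. If the lemma were false, (C) would give an orbit of $H$ at distance exactly $r$ from $p(t)$. There is no such orbit.
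\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:linking}]
Let $z$ and $z'$ be distinct orbits of one Hamiltonian, in the given class. Their difference $z-z'$ lifts to a closed loop in $\R^2\setminus\Z^2$. Let $\mathrm{lk}(z,z')$ be the sum of its winding numbers around the points of $\Z^2$. This does not depend on the lift or on the order of $z$ and $z'$. Let $\mathrm{lk}(P_j)$ be the sum over all pairs in $P_j$.

Consider two of the cylinders $u,u'$ that join $P_{j-1}$ to $P_j$. Their graphs in $\R\times S^1\times\T$ are holomorphic for a common almost complex structure, and they are disjoint near both ends. So they meet in finitely many points, each with positive multiplicity. Their intersection number is the algebraic number of zeros of $u-u'$. This equals the value of $\mathrm{lk}$ at the positive end minus its value at the negative end.

Thus $\mathrm{lk}(P_j)\ge\mathrm{lk}(P_{j-1})$, with equality only if the $k$ graphs are pairwise disjoint. Since $P_n=P_0$, equality holds for every $j$. The disjoint graphs form an isotopy between the braids of $P_{j-1}$ and $P_j$.
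\end{proof}

It remains to pass from braids to entropy. Let $f$ be a smooth diffeomorphism of $\T$ and $Q$ a finite invariant set. Let $\Gamma(f,Q)$ be the exponential growth rate of the action of $f$ on the conjugacy classes of $\pi_1(\T\setminus Q)$. It satisfies $\Gamma(f^k,Q)=k\Gamma(f,Q)$. Isotopic braids define conjugate mapping classes, so they have the same $\Gamma$. We use three known results.

\begin{enumerate}
\item[(E1)] $\htop(f)\ge\Gamma(f,Q)$ \cite{Bowen}.
\item[(E2)] If $\htop(f)>0$, then for every $\epsilon>0$ there is a hyperbolic periodic orbit $P$ with $\Gamma(f,P)>\htop(f)-\epsilon$ \cite[Appendix B]{AM}.
\item[(E3)] $\htop$ is upper semicontinuous in the $C^\infty$-topology \cite{Yomdin,Newhouse}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
We may assume that $\htop(\phi)>0$. Suppose first that $M=\T$. Take $P$ from (E2), of period $k$. Its points are non-degenerate fixed points of $\phi^k$. Their trajectories are freely homotopic, because a lift of $\phi$ to $\R^2$ commutes with the deck translations. Let $\delta'$ be the constant of Theorem \ref{thm:braid} for $(\phi^k,P)$, and put $\delta=\delta'/k$.

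Let $\gamma(\psi\phi^{-1})<\delta$. The triangle inequality and conjugation invariance give $\gamma(\psi^k\phi^{-k})<\delta'$. Choose non-degenerate maps $f_n\in\Ham(\T)$ that converge to $\psi^k$ in $C^\infty$. For large $n$, Theorem \ref{thm:braid} and (E1) give $\htop(f_n)\ge k\Gamma(\phi,P)$. By (E3),
\[
k\,\htop(\psi)=\htop(\psi^k)\ge k\Gamma(\phi,P)>k\big(\htop(\phi)-\epsilon\big).
\]

Extension by the identity does not change entropy. All our statements are invariant under rescaling of the torus, since $\gamma$, $\nu$ and energies all scale like area. This settles the case of the cylinder.

For the plane, the torus must be large enough to contain the support of $\psi$. So we have to check that $\delta$ does not depend on its size. Choose $P$ in one torus. Enlarging the torus does not change $\Gamma(\phi,P)$ or the constants $m$ and $A$ for $(\phi^k,P)$. The constant $\epsilon_0$ can also be chosen uniformly. Indeed, the proof of Lemma \ref{lem:gap} applies equally to a sequence of growing flat tori, with the limit in (C) taken in $\R^2$. Hence $\delta$ is independent of the torus.
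\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~R.~R. Alves and M. Meiwes, \emph{Braid stability and the Hofer metric}, Ann. H. Lebesgue \textbf{7} (2024), 521--581.

\bibitem{AMS} M.~R.~R. Alves, M. Meiwes and B. Sohn, \emph{Robustness of topological entropy under small area deformations}, arXiv:2608.31132.

\bibitem{Angenent} S. Angenent, \emph{Parabolic equations for curves on surfaces I, II}, Ann. of Math. \textbf{132} (1990), 451--483, and \textbf{133} (1991), 171--215.

\bibitem{Bowen} R. Bowen, \emph{Entropy and the fundamental group}, in: The structure of attractors in dynamical systems, Lecture Notes in Math. 668, Springer, 1978, 21--29.

\bibitem{CG} D. Connery-Grigg, \emph{Hamiltonian Floer theory on surfaces: linking, positively transverse foliations and spectral invariants}, arXiv:2102.11231.

\bibitem{SRS} V. de Silva, J.~W. Robbin and D.~A. Salamon, \emph{Combinatorial Floer homology}, Mem. Amer. Math. Soc. \textbf{230} (2014), no. 1080.

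\bibitem{Dietzsch} P. Dietzsch, \emph{Bounding the Lagrangian Hofer metric via barcodes}, arXiv:2304.05628.

\bibitem{GanorTanny} Y. Ganor and S. Tanny, \emph{Floer theory of disjointly supported Hamiltonians on symplectically aspherical manifolds}, Algebr. Geom. Topol. \textbf{23} (2023), 645--732.

\bibitem{Grunder} N. Grunder, \emph{Braid stability and a Floer theory of braid isotopies}, arXiv:2609.34961.

\bibitem{HLS} V. Humili\`ere, F. Le Roux and S. Seyfaddini, \emph{Towards a dynamical interpretation of Hamiltonian spectral invariants on surfaces}, Geom. Topol. \textbf{20} (2016), 2253--2334.

\bibitem{Hutchings} M. Hutchings, \emph{Braid stability for periodic orbits of area-preserving surface diffeomorphisms}, arXiv:2303.07133.

\bibitem{Khanevsky} M. Khanevsky, \emph{Hofer's metric on the space of diameters}, J. Topol. Anal. \textbf{1} (2009), 407--416.

\bibitem{KS} A. Kislev and E. Shelukhin, \emph{Bounds on spectral norms and barcodes}, Geom. Topol. \textbf{25} (2021), 3257--3350.

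\bibitem{Newhouse} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. \textbf{129} (1989), 215--235.

\bibitem{Oaks} J.~A. Oaks, \emph{Singularities and self-intersections of curves evolving on surfaces}, Indiana Univ. Math. J. \textbf{43} (1994), 959--981.

\bibitem{Polterovich} L. Polterovich, \emph{The geometry of the group of symplectic diffeomorphisms}, Birkh\"auser, 2001.

\bibitem{Schwarz} M. Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. \textbf{193} (2000), 419--461.

\bibitem{Seyfaddini} S. Seyfaddini, \emph{$C^0$-limits of Hamiltonian paths and the Oh--Schwarz spectral invariants}, Int. Math. Res. Not. (2013), 4920--4960.

\bibitem{ThomasYau} R.~P. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. \textbf{10} (2002), 1075--1113.

\bibitem{Wang} M.-T. Wang, \emph{Deforming area preserving diffeomorphism of surfaces by mean curvature flow}, Math. Res. Lett. \textbf{8} (2001), 651--661.

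\bibitem{Yomdin} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987), 285--300.

\end{thebibliography}

\end{document}
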